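\documentclass[11pt]{amsart}

\usepackage{geometry, amsmath, amssymb, amsthm, mathrsfs}
\usepackage{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sS}{\mathscr{S}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Int}{Int}

\title[Stein fillability of contact five-spheres]{A note on Stein fillability of contact structures on the five-sphere}
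\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $S^5$ carries infinitely many contact structures that are exactly fillable but not Stein fillable.
This settles the one dimension left open for spheres by the work of Bowden, Gironella, Moreno and Zhou.
The same holds on every closed $5$-manifold, in every almost contact class that contains an exactly fillable structure.
The obstruction is a cup product of two linking classes, which we control by holomorphic disks and annuli.
\end{abstract}

\maketitle

\section{Introduction}\label{section: intro}

A contact manifold can bound a symplectic manifold in several senses, and a recurring task in contact topology is to tell them apart.
Every Stein fillable contact structure is exactly fillable (see Section~\ref{section: definitions} for the definitions).
The converse was disproved by Bowden \cite{Bow} in dimension $3$, and by Bowden--Crowley--Stipsicz \cite{BCS} in higher dimensions by means of a topological obstruction.
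Later, Zhou \cite{Zhou} found examples in the dimensions $4m+3 \geq 7$ for which all topological obstructions vanish.

Spheres are the basic test case: they bound balls, and a contact structure on a sphere can be inserted into any contact manifold by connected sum.
On $S^3$, the only fillable contact structure is the standard one, by Eliashberg \cite{El_disks, El_20}.
On the other hand, Bowden--Gironella--Moreno--Zhou \cite{BGMZ} constructed exactly fillable, non-Stein fillable contact structures on all spheres of odd dimension at least $7$.
More generally, they did so on every Stein fillable contact manifold of dimension at least $7$ with torsion first Chern class.
The case of $S^5$ was left open there, and to our knowledge it has remained open.

Our main theorem settles this case.
(Contact manifolds are always closed, connected and cooriented.
Homology and cohomology have coefficients in $\Z/2\Z$ unless others are displayed, and $b_4(W)=\dim H_4(W)$.)

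\begin{theorem}\label{thm: main}
There is an exactly fillable contact structure $\xi_*$ on $S^5$ that is not Stein fillable.
Moreover, for every contact $5$-manifold $(M,\xi)$ and every integer $k \geq 1$, each exact filling $W$ of the connected sum of $(M,\xi)$ with $k$ copies of $(S^5,\xi_*)$ satisfies
$$
	b_4(W) \geq k/4.
$$
In particular, this connected sum is not Stein fillable.
\end{theorem}

The following consequence needs no assumption on the fundamental group or on the first Chern class.

\begin{corollary}\label{cor: main}
Let $(M,\xi)$ be an exactly fillable contact $5$-manifold, for instance the standard contact sphere.
Then, the almost contact class of $\xi$ contains infinitely many pairwise non-contactomorphic contact structures that are exactly fillable but not Stein fillable.
\end{corollary}

The proof starts from an argument of Oba \cite{Oba}, which builds on work of Popescu-Pampu \cite{PP}.
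A Stein filling has no homology above the middle dimension, so suitable cohomology classes of low degree extend from the boundary to the filling.
Their cup product then extends as well, and this may be impossible.
A sphere has no classes to which this could be applied, and we use linking classes instead.
After one Legendrian surgery, $(S^5,\xi_*)$ contains two disjoint $3$-spheres, which are belt spheres of subcritical handles.
Their linking classes have a non-zero cup product on a torus that bounds in the trace of the surgery.
In an exact filling $W$, each of the two spheres bounds a $4$-chain swept out by holomorphic disks.
If $H_4(W)=0$, the linking classes extend to the complements of these chains.
The value of the cup product on the torus is then a count of pairs of intersecting disks, and a moduli space of holomorphic annuli shows that this count is even.

Several ingredients are borrowed.
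Filling by holomorphic disks goes back to Gromov \cite{Gro} and Eliashberg \cite{El_disks}, and it was developed in higher dimensions in \cite{Nie} and \cite{MNW}.
Ghiggini--Niederkr\"uger--Wendl \cite{GNW} applied it to a single belt sphere; Section~\ref{section: disks} is a version of their construction.
The degeneration of an annulus into two disks is familiar from the Cardy relation (see e.g.\ \cite{Abo}).
Our example is built from the Liouville domains of Mitsumatsu \cite{Mit} and Geiges \cite{Gei}, and from the Lagrangian cylinders in them studied in \cite{CLMM}.
What is new is the relation between two belt spheres (Proposition~\ref{prop: obstruction}) and the example to which it applies (Proposition~\ref{prop: construction}).

The linear growth in Theorem~\ref{thm: main} is optimal up to the constant (see Example~\ref{ex: growth}).
The theorem also rules out strong fillings with $b_4=0$ (see Remark~\ref{rmk: strong}).
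Our argument does not, however, separate strong from exact fillability.

\begin{question}
Does $S^5$ carry a strongly fillable contact structure that is not exactly fillable?
\end{question}


\section{Non-Stein fillability of contact five-spheres}

\subsection{Fillings and standard spheres}\label{section: definitions}

We first fix terminology; a general reference is \cite{CE}.

A \textit{Liouville domain} is a compact manifold $W$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $Z$ defined by $\iota_Z d\lambda=\lambda$ points outward along $\del W$.
It is an \textit{exact filling} of the contact manifold $(\del W, \ker \lambda|_{\del W})$.
A contact manifold is \textit{Stein fillable} if it is the boundary of a Stein domain, equipped with the field of complex tangencies.
A Stein filling of a contact $5$-manifold is an exact filling.
It has the homotopy type of a CW complex of dimension at most $3$, and hence $b_4=0$.

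Write the points of $\C^3$ as $(w,z)$, where $w=p+iq$ with $p,q \in \R^2$, and $z=x+iy$.
Set
$$
	\lambda_0=\tfrac12(p\cdot dq-q\cdot dp+x\,dy-y\,dx), \qquad N_0=S^5 \cap \{q=0\}, \qquad B_0=N_0 \cap \{z=0\}.
$$
The form $\lambda_0$ defines the standard contact structure on the unit sphere $S^5$.
Its restriction to the $3$-sphere $N_0$ is $\frac12|z|^2\,d\vartheta$, where $\vartheta=\arg z$.

\begin{definition}
A \textit{standard sphere} in a contact $5$-manifold is the image $N$ of $N_0$ under a coorientation-preserving contact embedding of a neighborhood of $N_0$ in $S^5$.
We fix such an embedding, and write $B_N \subset N$ and $\vartheta_N \colon N \setminus B_N \rightarrow \R/2\pi\Z$ for the circle and the map corresponding to $B_0$ and $\vartheta$.
\end{definition}

\begin{lemma}\label{lem: belt}
The belt sphere of a $6$-dimensional Weinstein $2$-handle is a standard sphere.
\end{lemma}

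\begin{proof}
The handle \cite{Wei} is a region in $\C^3$ with the Liouville form $\lambda_1=\lambda_0+dh$, where $h=\frac32\, p\cdot q$.
Its Liouville vector field is
$$
	Z_1=2p\cdot\del_p-q\cdot\del_q+\tfrac12(x\del_x+y\del_y).
$$
The belt sphere is the intersection of the outgoing boundary with $\{q=0\}$.
The flow lines of $Z_1$ identify a neighborhood of it with a neighborhood of $N_0$ in $(S^5,\ker\lambda_1)$.
For $t \in [0,1]$, the form $\alpha_t=(\lambda_0+t\,dh)|_{S^5}$ is contact near $N_0$; let $R_t$ be its Reeb vector field.
Since $h$ vanishes on $N_0$, the flow $\psi_t$ of $-hR_t$ is defined near $N_0$ and fixes $N_0$.
Cartan's formula gives $\psi_t^*\alpha_t=\alpha_0$.
\end{proof}

Let $N$ be a closed $3$-dimensional submanifold of a closed $5$-manifold $M$ with $[N]=0$ in $H_3(M)$.
Let $P \subset M \setminus N$ be a surface for which $H_1(P) \rightarrow H_1(M)$ is zero.
The \textit{linking class} $\eta_N \in H^1(P)$ assigns to a loop in $P$ the mod $2$ intersection number of $N$ with any $2$-chain in $M$ bounded by that loop.

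\subsection{Proof of the main theorem}\label{section: proof}

Theorem~\ref{thm: main} follows from two propositions.
The first one is the obstruction, and it is proved in Section~\ref{section: obstruction}.

\begin{proposition}\label{prop: obstruction}
Let $W$ be an exact filling of a contact $5$-manifold $(M,\xi)$, and let $\sS$ be a finite set of pairwise disjoint standard spheres, each null-homologous in $M$.
Then, there are a $\Z/2\Z$-vector space $E$ with $\dim E \leq 2b_4(W)$ and a map $\kappa \colon \sS \rightarrow E$ with the following property.

Let $\sS_1$ and $\sS_2$ be disjoint subsets of $\sS$ with $\sum_{N \in \sS_i}\kappa(N)=0$ for $i=1,2$, and let $N_i$ be the union of the spheres in $\sS_i$.
Let $P \subset M \setminus (N_1 \cup N_2)$ be a closed connected oriented surface such that $H_1(P) \rightarrow H_1(M)$ is zero and $[P]=0$ in $H_2(W;\Z)$.
Then,
$$
	\langle \eta_{N_1} \smile \eta_{N_2}, [P] \rangle=0.
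$$
\end{proposition}

The second one provides the example, and it is proved in Section~\ref{section: construction}.

\begin{proposition}\label{prop: construction}
There are an exactly fillable contact structure $\xi_*$ on $S^5$ and a contact manifold $Y$, obtained from $(S^5,\xi_*)$ by Legendrian surgery along one $2$-sphere, with the following properties.
\begin{enumerate}
\item The manifold $Y$ is simply connected, and $H_2(Y;\Z)$ is generated by the belt sphere of the surgery.
\item There are disjoint null-homologous standard spheres $N_a, N_b \subset Y$ and a torus $P \subset Y \setminus (N_a \cup N_b)$ with $\langle \eta_{N_a} \smile \eta_{N_b}, [P] \rangle=1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Take $\xi_*$ from Proposition~\ref{prop: construction}.
We may form each connected sum at a Darboux ball of $S^5$ that is disjoint from the surgery region and, viewed in $Y$, from $N_a \cup N_b \cup P$.
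Attaching $k$ Weinstein $3$-handles to $W$ gives an exact filling $W^+$ of the connected sum of $M$ with $k$ copies of $Y$, and $b_4(W^+)=b_4(W)$.

Let $N_a^j$, $N_b^j$ and $P^j$ be the copies of $N_a$, $N_b$ and $P$ in the $j$th copy of $Y$.
These spheres, and all loops in $P^j$, bound within that summand.
The torus $P^j$ is homologous to a multiple of the boundary of a cocore, so $[P^j]=0$ in $H_2(W^+;\Z)$.
Apply Proposition~\ref{prop: obstruction} to $W^+$ and the $2k$ spheres.

Suppose that $k>4b_4(W)$, so that $k>2\dim E$.
Among the vectors $\kappa(N_a^1), \dots, \kappa(N_a^k)$, those not lying in the span of the others are linearly independent.
Hence, there are at most $\dim E$ of them, and the same is true for the vectors $\kappa(N_b^j)$.
We can therefore find an index $j$ and subsets $I_a, I_b \subset \{1,\dots,k\}$, both containing $j$, such that
$$
	\sum_{l \in I_a}\kappa(N_a^l)=0=\sum_{l \in I_b}\kappa(N_b^l).
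$$
Put $N_1=\bigcup_{l \in I_a}N_a^l$ and $N_2=\bigcup_{l \in I_b}N_b^l$.
Only the spheres in the $j$th summand can link a loop in $P^j$, and so
$$
	\langle \eta_{N_1} \smile \eta_{N_2}, [P^j] \rangle=\langle \eta_{N_a} \smile \eta_{N_b}, [P] \rangle=1.
$$
This contradicts Proposition~\ref{prop: obstruction}.

Thus $b_4(W) \geq k/4>0$, and $W$ is not a Stein filling.
The first assertion of the theorem is the case where $k=1$ and $(M,\xi)$ is the standard contact sphere.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: main}]
Regard the connected sum of $(M,\xi)$ with $k$ copies of $(S^5,\xi_*)$ as a contact structure $\xi_k$ on $M$ that agrees with $\xi$ outside a ball.
It is homotopic to $\xi$ as an almost contact structure because
$$
	\pi_5(SO(5)/U(2))=\pi_5(\mathbb{CP}^3)=0.
$$
A boundary connected sum of exact fillings is an exact filling of $\xi_k$.
The minimum of $b_4$ over all exact fillings is a contactomorphism invariant.
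For $\xi_k$ it is finite and at least $k/4$, so it takes infinitely many values as $k$ varies.
None of the $\xi_k$ is Stein fillable by Theorem~\ref{thm: main}.
\end{proof}

\begin{remark}\label{rmk: strong}
If $(W,\omega)$ is a $6$-dimensional strong filling with $b_4(W)=0$, then $H^2(W,\del W;\R) \cong H_4(W;\R)=0$.
The Liouville form near $\del W$ therefore extends to a primitive of $\omega$.
Hence, the contact manifolds in Theorem~\ref{thm: main} have no strong filling with the homotopy type of a CW complex of dimension at most $3$.
\end{remark}


\section{The cup product obstruction}\label{section: obstruction}

In this section, $(W,\lambda)$, $(M,\xi)$ and $\sS$ are as in Proposition~\ref{prop: obstruction}.

\subsection{Holomorphic disks}\label{section: disks}

Choose a contact form $\alpha$ for $\xi$ that agrees with $\lambda_0|_{S^5}$ near each $N \in \sS$.
Replacing $W$ by a diffeomorphic domain in its completion, we may assume that $\lambda|_M=\alpha$.
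The Liouville flows then identify a neighborhood of $N$ in $(W,\lambda)$ with a neighborhood of $N_0$ in the closed unit ball $(B^6,\lambda_0)$.
We take these neighborhoods to be disjoint.
For small $\delta>0$, they contain the sets
$$
	K_N=B^6 \cap \{|p| \geq 1-\delta\} \quad \text{and} \quad O_N=B^6 \cap \{|p|>1-\delta\},
$$
which are a closed and an open neighborhood of $B_N$ in $W$, respectively.

Let $J$ be a $d\lambda$-compatible almost complex structure on $W$ that equals $i$ on every $K_N$ and preserves $\xi$ along $M$.
Then $M$ is strictly $J$-convex.
These conditions do not restrict $J$ on the open set $U=\Int W \setminus \bigcup_N K_N$.

\begin{lemma}\label{lem: boundary}
Let $\Sigma$ be a compact connected Riemann surface, and let $u \colon \Sigma \rightarrow W$ be a non-constant $J$-holomorphic map with $u(\del\Sigma) \subset \bigcup_{N \in \sS}N$.
\begin{enumerate}
\item We have $u^{-1}(M)=\del\Sigma \neq \emptyset$, and $u$ is transverse to $M$.
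Each boundary circle is mapped into some $N \setminus B_N$, and $\vartheta_N \circ u$ restricts on it to a covering map of positive degree.
The energy $\int_\Sigma u^*d\lambda$ is at most $\pi$ times the sum of these degrees.
\item If $u(\Sigma)$ meets $O_N$, then $u(\Sigma) \subset K_N$.
If $u(\Sigma) \subset K_N$, then $w \circ u$ is a constant in $\R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Exactness shows that $\del\Sigma \neq \emptyset$.
As $M$ is $J$-convex, the maximum principle gives $u^{-1}(M)=\del\Sigma$.
The Hopf boundary lemma shows that $u$ is transverse to $M$ and that $u^*\alpha$ is positive on $\del\Sigma$.
The remaining claims follow from $\alpha|_N=\frac12|z|^2d\vartheta_N$ and Stokes' theorem.

(2) Suppose that $u(\Sigma)$ meets $O_N$.
Then, for some unit vector $e \in \R^2$, it meets the cap $B^6 \cap \{e\cdot p>1-\delta\}$, which is open in $W$ and has closure in $K_N$.
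Let $G$ be a component of the preimage of this cap, and consider the function
$$
	g=e\cdot(w\circ u)-(1-\delta)
$$
on $\overline{G}$.
It is holomorphic on $G$, real on $G \cap \del\Sigma$, and purely imaginary on $\overline{G} \setminus G$.
The harmonic function $\operatorname{Im}(g^2)$ thus vanishes on the frontier of $G \setminus \del\Sigma$, and hence everywhere.
It follows that $g$ is a constant with positive real part.
Therefore $\overline{G}=G=\Sigma$, and $u(\Sigma) \subset K_N$.

If $u(\Sigma) \subset K_N$, then $q \circ u$ is harmonic and vanishes on $\del\Sigma$.
So the holomorphic map $w \circ u$ is real, and hence constant.
\end{proof}

Let $\D \subset \C$ be the closed unit disk.
We call a $J$-holomorphic map $(\D,\del\D) \rightarrow (W,N)$ of boundary degree one an \textit{$N$-disk}.
For distinct $N,N' \in \sS$, an \textit{$(N,N')$-annulus} is a $J$-holomorphic annulus with one boundary circle on $N$ and the other on $N'$, both of degree one.
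The submanifold $N \setminus B_N$ is totally real, since $TN \cap \xi$ is a Lagrangian subbundle of $\xi$ there.
It is also orientable.
Thus, each of these curves has an even Maslov index $\mu$.

By Lemma~\ref{lem: boundary}, no $(N,N')$-annulus meets $O_N \cup O_{N'}$.
Moreover, up to reparametrization, the $N$-disks that meet $O_N$ or lie in $K_N$ are exactly the \textit{Bishop disks}
$$
	\zeta \mapsto \bigl(p,\sqrt{1-|p|^2}\,\zeta\bigr), \qquad p \in \R^2, \quad 1-\delta \leq |p|<1.
$$

\begin{lemma}\label{lem: generic}
After a generic perturbation of $J$ on $U$, the following hold for all distinct $N,N' \in \sS$.
\begin{enumerate}
\item Every $N$-disk is Fredholm regular.
\item Every $(N,N')$-annulus is Fredholm regular, its modulus being allowed to vary.
\item The evaluation maps at $0$ on the spaces of $N$-disks and of $N'$-disks are transverse to each other.
\end{enumerate}
\end{lemma}

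\begin{proof}
For a Bishop disk, the linearized problem has a rank one subproblem of Maslov index $2$ in the $z$-direction, and the quotient is the standard problem for $(\C^2,\R^2)$.
Both are surjective, so Bishop disks are regular and have $\mu=2$.

Every other curve under consideration meets $U$.
Each curve $u$ embeds its boundary, is an immersion along it, and satisfies $u^{-1}(M)=\del\Sigma$.
Hence, all points near $\del\Sigma$ are injective points.
The proper map $\Int\Sigma \rightarrow \Int W$ is a branched cover of a simple curve, by the argument of \cite[Proposition~2.5.1]{MS}, and the degree of this cover must be one.
Thus, injective points are dense.
In the same way, an $N$-disk and an $N'$-disk have only finitely many common points, because they are disjoint near $M$.

We now use the transversality theorem for simple curves \cite[Sections~3.2 and 3.4]{MS}; see \cite{Nie} for totally real boundary conditions.
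It states that the universal moduli space is cut out transversely, and that evaluation at an interior point is a submersion on it.
For both statements it suffices to vary $J$ near the image of one injective point.
The Sard--Smale theorem gives (1) and (2).
For (3), note that if an $N$-disk and an $N'$-disk intersect, then one of them is not a Bishop disk.
That disk has an injective point mapped into $U$ and away from the other disk.
So the universal evaluation map of pairs is transverse to the diagonal, and the Sard--Smale theorem applies again.
\end{proof}

Fix such a $J$.
Let $\overline{\cC}_N$ be the union of $B_N$ and the space of pairs $(u,\zeta)$ modulo $\operatorname{Aut}(\D)$, where $u$ is an $N$-disk and $\zeta \in \D$.
Here, the points of $B_N$ are regarded as limits of shrinking Bishop disks.
Define $\ev \colon \overline{\cC}_N \rightarrow W$ by $\ev[u,\zeta]=u(\zeta)$, and as the inclusion on $B_N$.

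\begin{lemma}\label{lem: disks}
The space $\overline{\cC}_N$ is a compact manifold with boundary, whose components have even dimensions $\mu+2 \geq 2$.
We have $\ev^{-1}(M)=\del\overline{\cC}_N$ and $\ev(\del\overline{\cC}_N) \subset N$.
If $\overline{\cC}{}_N^{d}$ denotes the $d$-dimensional part, then $\ev \colon \del\overline{\cC}{}_N^{4} \rightarrow N$ has odd degree.
\end{lemma}

\begin{proof}
The $N$-disks of Maslov index $\mu$ form a manifold of dimension $\mu+3$, on which $\operatorname{Aut}(\D)$ acts freely and properly.
Hence $\mu \geq 0$, and $\overline{\cC}_N \setminus B_N$ is a closed disk bundle over the quotient.
The map $\ev$ identifies $\ev^{-1}(O_N)$ with $O_N \cap \{q=0\}$.
This gives a chart near $B_N$, and it shows that a point of $N \cap O_N$ is a regular value of $\ev|_{\del\overline{\cC}{}^4_N}$ with exactly one preimage.

It remains to see that the $N$-disks missing $O_N$ form a compact set modulo $\operatorname{Aut}(\D)$.
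They have energy at most $\pi$, and their boundaries lie in a compact subset of the totally real submanifold $N \setminus B_N$.
By Gromov compactness for totally real boundary conditions \cite{IS}, any sequence of them subconverges to a tree of disks and spheres, of total boundary degree one.
By Lemma~\ref{lem: boundary}(1), this tree has exactly one non-constant component, which is an $N$-disk.
\end{proof}

Let $\kappa_2(N) \in H^2(W)$ and $\kappa_4(N) \in H^4(W)$ be the Poincar\'e duals of the classes of $\overline{\cC}{}_N^{4}$ and $\overline{\cC}{}_N^{2}$ in $H_*(W,M)$.
By Lemma~\ref{lem: disks}, the restriction of $\kappa_2(N)$ to $M$ is dual to $[N]=0$.
Thus,
\begin{equation}\label{eq: kappa}
	\kappa(N):=(\kappa_2(N),\kappa_4(N)) \in E:=\ker\bigl(H^2(W) \rightarrow H^2(M)\bigr) \oplus H^4(W).
\end{equation}
The first summand of $E$ is a quotient of $H^2(W,M) \cong H_4(W)$, so $\dim E \leq 2b_4(W)$.

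\subsection{Holomorphic annuli}\label{section: annuli}

For $\epsilon \in [0,1)$, set
$$
	A_\epsilon=\{(\zeta_1,\zeta_2) \in \D \times \D \mid \zeta_1\zeta_2=\epsilon\}.
$$
This is an annulus for $\epsilon>0$, and $A_0$ consists of two disks joined at their centers.
Fix distinct $N,N' \in \sS$.
Consider the pairs $(\epsilon,u)$, where $\epsilon>0$ and $u \colon A_\epsilon \rightarrow W$ is an $(N,N')$-annulus with $\mu=4$ that maps $\{|\zeta_1|=1\}$ to $N$.
For fixed $\epsilon$ the index is $3\chi(A_\epsilon)+\mu=4$, so these pairs form a manifold of dimension $5$.
Let $\cA$ be the subset defined by
\begin{equation}\label{eq: markers}
	\vartheta_N(u(1,\epsilon))=0, \qquad \vartheta_{N'}(u(\epsilon,1))=0.
\end{equation}
We may add a constant to each $\vartheta_N$ by rotating the coordinate $z$ in its model.
By Sard's theorem, we can thereby arrange that $\cA$ is a $3$-manifold for every pair $(N,N')$.

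Since $\vartheta_N \circ u|_{\del\D}$ is a diffeomorphism for every $N$-disk $u$, the map $u \mapsto [u,0]$ identifies
$$
	\cC_N=\{u \mid u \text{ is an $N$-disk with } \vartheta_N(u(1))=0\}
$$
with the interior of $\overline{\cC}_N$.
The analogue of $\cA$ for $\epsilon=0$ is
$$
	\cA_0=\{(u,v) \in \cC_N \times \cC_{N'} \mid u(0)=v(0),\ \mu(u)+\mu(v)=4\}.
$$
It is the union of the fiber products of $\cC_N^{d}$ and $\cC_{N'}^{8-d}$ over $W$ for $d=2,4,6$.
By Lemma~\ref{lem: generic}(3), it is a surface.
It is closed by Lemma~\ref{lem: disks}, because the images of $\overline{\cC}_N$ and $\overline{\cC}_{N'}$ have no common point in $M$.
Define $\sigma_{N,N'} \colon \cA_0 \times [-1,1] \rightarrow W$ by
$$
	\sigma_{N,N'}(u,v,t)=\begin{cases} u(-t) & \text{if } t \leq 0, \\ v(t) & \text{if } t \geq 0. \end{cases}
$$

\begin{lemma}\label{lem: annuli}
The class of $\sigma_{N,N'}$ in $H_3(W,N \cup N')$ is zero.
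\end{lemma}

\begin{proof}
We claim that $\overline{\cA}=\cA \cup \cA_0$, with the Gromov topology, is a compact topological $3$-manifold with boundary $\cA_0$.

Take a sequence $(\epsilon_\nu,u_\nu)$ in $\cA$.
The energies are at most $2\pi$, and the curves miss $O_N \cup O_{N'}$.
Every radial segment of $A_{\epsilon_\nu}$ is mapped to a path from $N$ to $N'$.
By the Cauchy--Schwarz inequality, the energy is therefore at least a positive constant times $1/|\log\epsilon_\nu|$.
Hence, after passing to a subsequence, $\epsilon_\nu \rightarrow \epsilon<1$.
By Gromov compactness \cite{IS}, a further subsequence converges to a $J$-holomorphic map on $A_\epsilon$ with bubbles attached.
Exactness excludes sphere bubbles, including those in the neck when $\epsilon=0$.

The limit map is non-constant on each irreducible component of $A_\epsilon$.
For $\epsilon>0$, this is clear from $N \cap N'=\emptyset$.
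For $\epsilon=0$, suppose that one of the two disks is constant.
Then the node is mapped to $M$, so the other disk is constant by Lemma~\ref{lem: boundary}(1), which again contradicts $N \cap N'=\emptyset$.
Consequently, both boundary circles of $A_\epsilon$ have positive degree in the limit.
A disk bubble would also have positive degree, whereas the total degree on each of $N$ and $N'$ is one.
So there are no bubbles, the conditions \eqref{eq: markers} pass to the limit, and $\overline{\cA}$ is compact.

Next, we use the gluing theorem at an interior node; see \cite[Chapter~10]{MS}, and \cite{Liu} for curves with boundary.
(The boundary conditions there are Lagrangian, but gluing at an interior node needs only that they be totally real.)
Suppose that both components of a nodal curve are regular, and that the matching condition at the node and any further point constraints are cut out transversely.
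The theorem states that the nearby solutions are then parametrized, homeomorphically, by the nearby nodal solutions and the smoothing parameter of the node.
Here, the hypotheses hold by Lemma~\ref{lem: generic}; the constraints \eqref{eq: markers} are transverse at $\epsilon=0$ because each disk can be rotated about its center.
Our smoothing parameter $\epsilon$ is real and non-negative.
Thus, each point of $\cA_0$ has a neighborhood in $\overline{\cA}$ homeomorphic to the product of an open subset of $\cA_0$ with $[0,\epsilon_0)$.
This proves the claim.

Parametrize the arc $A_\epsilon \cap [0,1]^2$ by $t=(\zeta_2-\zeta_1)/(1-\epsilon) \in [-1,1]$.
Restricting the curves to these arcs gives a map $\overline{\cA} \times [-1,1] \rightarrow W$.
It is continuous, since Gromov convergence without bubbles is uniform, also across the neck.
It extends $\sigma_{N,N'}$ and sends $\overline{\cA} \times \{\pm1\}$ into $N \cup N'$.
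The lemma follows.
\end{proof}

\subsection{Extension of the linking classes}\label{section: extension}

The rest of the argument is topological.

\begin{proof}[Proof of Proposition~\ref{prop: obstruction}]
Define $E$ and $\kappa$ by \eqref{eq: kappa}, and let $\sS_1$, $\sS_2$ and $P$ be as in the statement.
Write $\overline{\cC}{}_i^{d}$ for the disjoint union of the $\overline{\cC}{}_N^{d}$ with $N \in \sS_i$.
Let $\cC_i^d$ be its interior and $X_i^d \subset W$ its image.
Let $\sigma$ be the union of the maps $\sigma_{N,N'}$ with $N \in \sS_1$ and $N' \in \sS_2$.

\textit{Step 1: extending the classes.}
For $d=2,4$, intersection with $\overline{\cC}{}_i^{d}$ defines a class in $H^{6-d}(W,W \setminus X_i^d)$.
Its image in $H^{6-d}(W)$ is $\sum_{N \in \sS_i}\kappa_{6-d}(N)=0$.
By the exact sequence
$$
	H^{5-d}(W \setminus X_i^d) \rightarrow H^{6-d}(W,W \setminus X_i^d) \rightarrow H^{6-d}(W),
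$$
there is a class $\tilde\eta_i^{\,d} \in H^{5-d}(W \setminus X_i^d)$ such that
\begin{equation}\label{eq: extension}
	\langle \tilde\eta_i^{\,d}, \del\Gamma \rangle=\Gamma \cdot \overline{\cC}{}_i^{d}
\end{equation}
for every $(6-d)$-chain $\Gamma$ in $W$ whose boundary misses $X_i^d$.
If $d=4$ and $\Gamma$ lies in $M$, the right-hand side is the intersection number of $\Gamma$ with $N_i$ in $M$, by Lemma~\ref{lem: disks}.
Hence, $\tilde\eta_i^{\,4}$ restricts to $\eta_{N_i}$ on $P$.

\textit{Step 2: localizing the cup product.}
Oriented bordism agrees with integral homology in degree $2$.
So there are a compact connected $3$-manifold $Q$ with $\del Q=P$ and a smooth map $f \colon Q \rightarrow W$ that extends the inclusion of $P$ and sends $\Int Q$ into $\Int W$.
The surface $P$ misses all the sets $X_i^d$.
After a perturbation in $\Int Q$, the map $f$ is transverse to $\ev$ on each $\cC_i^d$, and to the restrictions of $\sigma$ to $\{t<0\}$, $\{t=0\}$ and $\{t>0\}$.
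For dimension reasons, $f$ then misses $X_1^2$, $X_2^2$ and $\sigma(\{t=0\})$.
The space
$$
	\ell_i^d=\{(m,u) \in Q \times \cC_i^d \mid f(m)=u(0)\}
$$
is a closed manifold of dimension $d-3$, and we regard it as a cycle in $Q$ by projection.

The images of $\ell_1^4$ and $\ell_2^4$ in $\Int Q$ are disjoint, since $f$ misses $\sigma(\{t=0\})$.
Choose disjoint compact $3$-dimensional submanifolds $Q_1,Q_2 \subset \Int Q$ containing them in their respective interiors.
The class $a_i=f^*\tilde\eta_i^{\,4}$ is defined on $Q \setminus \Int Q_i$.
The product $a_1 \smile a_2$ vanishes on the total boundary of $Q \setminus \Int(Q_1 \cup Q_2)$, and so
$$
	\langle a_1 \smile a_2,[P] \rangle=\langle a_1 \smile a_2,[\del Q_1] \rangle+\langle a_1 \smile a_2,[\del Q_2] \rangle.
$$
By \eqref{eq: extension}, the coboundary of $a_1|_{\del Q_1}$ in $H^2(Q_1,\del Q_1)$ is Poincar\'e dual to $\ell_1^4$.
As $a_2$ is defined on all of $Q_1$, the first term on the right equals $\langle a_2,\ell_1^4 \rangle$.
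Treating the second term in the same way, we obtain
\begin{equation}\label{eq: residue}
	\langle \eta_{N_1} \smile \eta_{N_2},[P] \rangle=\langle a_2,\ell_1^4 \rangle+\langle a_1,\ell_2^4 \rangle.
\end{equation}

\textit{Step 3: using the annuli.}
The map $f$ represents a class in $H_3(W,M \setminus (N_1 \cup N_2))$, which can be intersected with classes in $H_3(W,N_1 \cup N_2)$.
Lemma~\ref{lem: annuli} gives $f \cdot \sigma=0$.
On the other hand,
$$
	f \cdot \sigma=\sum_{d=2,4,6}\bigl(n_{12}^d+n_{21}^d\bigr),
$$
where $n_{ij}^d$ is the mod $2$ number of solutions $(m,u,v,t) \in Q \times \cC_i^d \times \cC_j^{8-d} \times (0,1)$ of
$$
	u(0)=v(0), \qquad f(m)=u(t).
$$
The automorphism $\zeta \mapsto (\zeta+t)/(1+t\zeta)$ of $\D$ fixes $1$, sends $0$ to $t$, and sends $-t$ to $0$.
Precomposing $u$ with it is a diffeomorphism of $\cC_i^d \times (0,1)$, which turns the equations into
$$
	u(-t)=v(0), \qquad f(m)=u(0).
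$$
Therefore $n_{ij}^d=\Gamma_i^d \cdot \overline{\cC}{}_j^{8-d}$, where
$$
	\Gamma_i^d \colon \ell_i^d \times [0,1] \rightarrow W, \qquad (m,u,t) \mapsto u(-t).
$$
The end $t=0$ of this chain is $f_*\ell_i^d$, which misses $X_j^{8-d}$ because $f$ misses $\sigma(\{t=0\})$.
The end $t=1$ lies in $N_i$, which is disjoint from $X_j^{8-d}$, and it avoids the circles $B_N$.
We now consider the three values of $d$.

For $d=2$, the space $\ell_i^2$ is empty, and so $n_{ij}^2=0$.

For $d=4$, the end $t=1$ bounds in $N_i$, since $H_1(S^3)=0$.
Thus, \eqref{eq: extension} gives $n_{ij}^4=\langle a_j,\ell_i^4 \rangle$.

For $d=6$, the end $t=0$ factors through $f \colon Q \rightarrow W \setminus X_j^2$, and $H_3(Q)=0$.
The end $t=1$ lies in the union of the sets $N \setminus B_N$ with $N \in \sS_i$, and $H_3(N \setminus B_N)=0$.
Both ends are therefore null-homologous in $W \setminus X_j^2$, and \eqref{eq: extension} gives $n_{ij}^6=0$.

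Altogether, $0=f \cdot \sigma=\langle a_2,\ell_1^4 \rangle+\langle a_1,\ell_2^4 \rangle$.
In view of \eqref{eq: residue}, this proves the proposition.
\end{proof}


\section{Construction of the contact sphere}\label{section: construction}

We shall construct $Y$ as the boundary of a Liouville domain, and then obtain $(S^5,\xi_*)$ by removing a Lagrangian disk from this domain.
In this section, Lagrangian submanifolds are properly embedded, with boundary in the boundary of the domain.

We use two elementary facts about surgery on a closed oriented $5$-manifold $V$; compare \cite[Section~5]{KM}.
\begin{itemize}
\item[(S1)] If $V'$ results from surgery along $m$ disjoint circles, then $\pi_1(V')$ is the quotient of $\pi_1(V)$ by their normal closure.
There is an exact sequence
$$
	0 \rightarrow H_2(V;\Z) \rightarrow H_2(V';\Z) \rightarrow \Z^m \rightarrow H_1(V;\Z),
$$
whose last map is given by the classes of the circles.
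\item[(S2)] Suppose that $H_2(V;\Z)$ is free, and that $V'$ results from surgery along a $2$-sphere whose class $c$ is part of a basis.
Then $\pi_1(V') \cong \pi_1(V)$ and $H_2(V';\Z) \cong H_2(V;\Z)/\Z c$.
\end{itemize}

\begin{lemma}\label{lem: torus}
There are a $6$-dimensional Liouville domain $(W_1,\lambda)$ with connected boundary and a Lagrangian solid torus $L \subset W_1$ with $\lambda|_L=0$, such that the inclusion of $\Lambda=\del L$ into $\del W_1$ induces isomorphisms on $\pi_1$ and on $H_2(\,\cdot\,;\Z)$.
\end{lemma}

\begin{proof}
Let $e^{\pm\tau}$ be the eigenvalues of $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.
Choose non-zero constant $1$-forms $\gamma_\pm$ on $T^2=\R^2/\Z^2$ with $A^*\gamma_\pm=e^{\pm\tau}\gamma_\pm$.
The forms $\beta_\pm=e^{\pm s}\gamma_\pm$ descend to the torus bundle
$$
	S=(T^2 \times \R)/\bigl((\mathbf{x},s) \sim (A\mathbf{x},s-\tau)\bigr).
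$$
On $S \times S^1 \times D^2$, with coordinates $\phi \in S^1$ and $(r_1,r_2) \in D^2$, set
$$
	\lambda=\beta_++r_1\beta_-+r_2\,d\phi.
$$
This is a model for the product of the domain in \cite{Mit, Gei} with $T^*S^1$.
We have
$$
	d\lambda=ds \wedge \beta_++(dr_1-r_1\,ds) \wedge \beta_-+dr_2 \wedge d\phi.
$$
The six $1$-forms on the right are a global coframe, so $d\lambda$ is symplectic and the tangent bundle is symplectically trivial.
The Liouville vector field is $\del_s+2r_1\del_{r_1}+r_2\del_{r_2}$, which points outward along the boundary.

The form $\lambda$ vanishes on the solid torus $L=\{\mathbf{x}=0,\ \phi=0\}$.
The boundary $S \times S^1 \times \del D^2$ fibers over $(\R/\tau\Z) \times \del D^2$ with fiber $T^3$, and $\Lambda$ is a section.
The integral homology of the boundary is free, since $\det(A-I)=-1$ gives $H_1(S;\Z) \cong \Z$.

We now attach Weinstein handles away from $\Lambda$.
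First, represent three generators of $\pi_1(T^3)$ by disjoint isotropic circles that miss $\Lambda$, and attach $2$-handles along them.
Twisting the framing of the symplectic normal line bundle of such a circle once changes, by a generator of $\pi_1(U(3))$, the obstruction to extending the trivialization of the tangent bundle.
We can thus choose the framings so that the trivialization extends.
By (S1), the new boundary $V$ has the following properties:
\begin{equation}\label{eq: induction}
	\pi_1(\Lambda) \xrightarrow{\ \cong\ } \pi_1(V), \qquad H_2(V;\Z) \text{ is free}, \qquad \text{the domain has } c_1=0.
\end{equation}

Consider Hopf's exact sequence $\pi_2(V) \rightarrow H_2(V;\Z) \rightarrow H_2(\pi_1(V);\Z) \rightarrow 0$.
It shows that $H_2(V;\Z)$ is the direct sum of the infinite cyclic group $\Z[\Lambda]$ and the group of spherical classes.
If the latter is non-zero, let $g \colon S^2 \rightarrow V$ represent an element of a basis of it.
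The pull-back of the contact structure by $g$ and the bundle $TS^2 \otimes \C$ are both trivial complex bundles of rank two.
By Gromov's $h$-principle for Legendrian immersions (see \cite[Chapter~7]{CE}), such an isomorphism of bundles implies that $g$ is homotopic to a Legendrian immersion.
A generic one is an embedding and misses $\Lambda$.
Attach a Weinstein $3$-handle along it.
By (S2), this lowers the rank of $H_2(V;\Z)$ by one and preserves the first two conditions in \eqref{eq: induction}.
It also preserves the third, because the second cohomology of the new domain injects into that of the old one.
After finitely many such steps, we reach the required domain.
\end{proof}

The next lemma is well known; see e.g.\ \cite{CET} for dimension four.
We include a proof because our domain is not Weinstein.

\begin{lemma}\label{lem: carving}
Let $(W,\lambda)$ be a $6$-dimensional Liouville domain, and let $D \subset W$ be a Lagrangian $3$-disk with $\lambda|_D=0$.
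Then, the complement $W_*$ of an open tubular neighborhood of $D$, with corners rounded, admits the structure of a Liouville domain.
Moreover, $\del W$ is obtained from $\del W_*$ by a Legendrian surgery with belt sphere $\del D$.
\end{lemma}

\begin{proof}
In this proof, $p$ and $q$ denote coordinates in $\R^3$.
Equip $H=\{|p| \leq 1,\ |q| \leq 3\rho\}$ with the form $\lambda_H=2p\cdot dq+q\cdot dp$ of a Weinstein $3$-handle.
The Liouville vector field of $\lambda$ is tangent to $D$.
Parametrize $D$ by $H \cap \{q=0\}$ so that this vector field corresponds to $2p\cdot\del_p$ near $\del D$.
The Legendrian neighborhood theorem and the Liouville flows extend the parametrization near $\{|p|=1,\ q=0\}$ to an embedding that pulls $\lambda$ back to $\lambda_H$ and sends $\{|p|=1\}$ into $\del W$.
For small $\rho$, the relative Lagrangian neighborhood theorem extends it further to a symplectic embedding of $H$.

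On $H$ we then have $\lambda-\lambda_H=dg$, where $g$ vanishes near the connected set $\{|p|=1\}$.
Let $\chi$ be a function of $|q|$ that equals $1$ for $|q| \leq 2\rho$ and vanishes near $|q|=3\rho$.
The Liouville form $\lambda'=\lambda-d(\chi g)$ agrees with $\lambda$ near $\del W$ and with $\lambda_H$ on $\{|q| \leq 2\rho\}$.
On the latter set its Liouville vector field is $2p\cdot\del_p-q\cdot\del_q$.
So this vector field points outward along both boundary faces of $W \setminus \{|q|<\rho\}$.
Rounding the corner gives a Liouville domain $W_*$.
By construction, $(W,\lambda')$ is $W_*$ with a Weinstein handle attached along $\{p=0,\ |q|=\rho\}$, and $D$ is its cocore.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: construction}]
Take $W_1$, $L \cong S^1 \times D^2$ and $\Lambda$ from Lemma~\ref{lem: torus}, and put $V=\del W_1$.
Let $a=S^1 \times \{\mathrm{pt}\} \subset \Lambda$ be a longitude of $L$.
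Let $b \subset V \setminus \Lambda$ be an isotropic circle freely homotopic to a meridian of $L$.
Their classes form a basis of $\pi_1(V) \cong \Z^2$.
Let $P$ be a small smooth perturbation of $\Lambda$ that misses $a \cup b$.
Attach Weinstein $2$-handles along $a$ and $b$, thin enough to miss $P$.
Denote the resulting domain by $W_2$, its boundary by $Y$, and the two belt spheres by $N_a$ and $N_b$.
These are disjoint standard spheres by Lemma~\ref{lem: belt}.

The handle along $b$ is attached away from $\Lambda$, with any framing.
The handle along $a$ is attached so that $L$ extends over it, as in \cite{EGL}.
Namely, in the model of Lemma~\ref{lem: belt}, the form $\lambda_1$ vanishes on the subspace $\Pi=\{p=0,\ y=0\}$.
This subspace meets the attaching hypersurface $\{|q|=1\}$ in a Legendrian annulus around the attaching circle.
Using the Legendrian neighborhood theorem, we choose the attaching map so that it sends this annulus, near the circle, onto a neighborhood of $a$ in $\Lambda$.
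Both $L$ and $\Pi$ are tangent to the Liouville vector field.
Hence, $L$ and the part of $\Pi$ in the handle fit together to form a Lagrangian $D \subset W_2$ on which the Liouville form vanishes.
It is a solid torus with a $2$-handle attached along a longitude, so it is a $3$-disk.

By (S1), the manifold $Y$ is simply connected, and $H_2(Y;\Z)$ is infinite cyclic and generated by $[P]$.
In the trace of the two surgeries, $\del D$ is homologous to $\Lambda$, and hence to $P$.
This trace is obtained from $Y$ by attaching $4$-handles, so it has the same second homology as $Y$.
Therefore $[\del D]$ also generates $H_2(Y;\Z)$.
Since $N_a$ and $N_b$ miss $P$, Poincar\'e duality shows that they are null-homologous.

Let $V^\circ$ be the complement in $V$ of the two attaching regions, so that $H_1(V^\circ) \cong H_1(V)$.
A loop in $P$ of class $m_a[a]+m_b[b]$ is homologous in $V^\circ$ to $m_a$ parallel copies of $a$ together with $m_b$ parallel copies of $b$.
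A parallel copy of $a$ bounds a disk in $Y$ that meets $N_a$ transversely once and misses $N_b$, and similarly for $b$.
Thus, $\eta_{N_a}$ and $\eta_{N_b}$ form the basis of $H^1(P)$ dual to the basis $[a],[b]$ of $H_1(P) \cong H_1(V)$.
As $P$ is a torus, we get $\langle \eta_{N_a} \smile \eta_{N_b},[P] \rangle=1$.

Finally, apply Lemma~\ref{lem: carving} to $D \subset W_2$.
The boundary of the resulting Liouville domain $W_*$ is obtained from $Y$ by surgery along $\del D$.
By (S2), it is simply connected and has trivial second integral homology, so it is a homotopy $5$-sphere.
It is diffeomorphic to $S^5$ by \cite{KM} and the $h$-cobordism theorem.
Let $\xi_*$ be its contact structure.
Then $Y$ is obtained from $(S^5,\xi_*)$ by a Legendrian surgery with belt sphere $\del D$, and (1) and (2) have been verified above.
\end{proof}

\begin{example}\label{ex: growth}
The domain $S \times S^1 \times D^2$ has $b_4=1$, and attaching handles of index at most $3$ does not change $b_4$.
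Hence $b_4(W_*)=b_4(W_2)=1$, and the boundary connected sum of $k$ copies of $W_*$ has $b_4=k$.
The smallest value of $b_4$ among the exact fillings of the $k$-fold connected sum of $(S^5,\xi_*)$ therefore lies between $k/4$ and $k$.
\end{example}


\begin{thebibliography}{99}

\bibitem{Abo} M.~Abouzaid, \textit{A geometric criterion for generating the Fukaya category}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{112} (2010), 191--240.

\bibitem{Bow} J.~Bowden, \textit{Exactly fillable contact structures without Stein fillings}, Algebr. Geom. Topol. \textbf{12} (2012), 1803--1810.

\bibitem{BCS} J.~Bowden, D.~Crowley and A.~I.~Stipsicz, \textit{The topology of Stein fillable manifolds in high dimensions I}, Proc. Lond. Math. Soc. \textbf{109} (2014), 1363--1401.

\bibitem{BGMZ} J.~Bowden, F.~Gironella, A.~Moreno and Z.~Zhou, \textit{Tight contact structures without symplectic fillings are everywhere}, arXiv:2211.03680.

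\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \textit{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. \textbf{59}, 2012.

\bibitem{CLMM} K.~Cieliebak, O.~Lazarev, T.~Massoni and A.~Moreno, \textit{Floer theory of Anosov flows in dimension three}, arXiv:2211.07453.

\bibitem{CET} J.~Conway, J.~B.~Etnyre and B.~Tosun, \textit{Symplectic fillings, contact surgeries, and Lagrangian disks}, Int. Math. Res. Not. (2021), 6020--6050.

\bibitem{El_disks} Y.~Eliashberg, \textit{Filling by holomorphic discs and its applications}, Geometry of low-dimensional manifolds, 2, London Math. Soc. Lecture Note Ser. \textbf{151}, 1990, 45--67.

\bibitem{El_20} Y.~Eliashberg, \textit{Contact $3$-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992), 165--192.

\bibitem{EGL} Y.~Eliashberg, S.~Ganatra and O.~Lazarev, \textit{Flexible Lagrangians}, Int. Math. Res. Not. (2020), 2408--2435.

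\bibitem{Gei} H.~Geiges, \textit{Examples of symplectic $4$-manifolds with disconnected boundary of contact type}, Bull. London Math. Soc. \textbf{27} (1995), 278--280.

\bibitem{GNW} P.~Ghiggini, K.~Niederkr\"uger and C.~Wendl, \textit{Subcritical contact surgeries and the topology of symplectic fillings}, J. \'Ec. polytech. Math. \textbf{3} (2016), 163--208.

\bibitem{Gro} M.~Gromov, \textit{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{IS} S.~Ivashkovich and V.~Shevchishin, \textit{Gromov compactness theorem for $J$-complex curves with boundary}, Int. Math. Res. Not. (2000), 1167--1206.

\bibitem{KM} M.~A.~Kervaire and J.~W.~Milnor, \textit{Groups of homotopy spheres: I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem{Liu} C.-C.~M.~Liu, \textit{Moduli of $J$-holomorphic curves with Lagrangian boundary conditions and open Gromov--Witten invariants for an $S^1$-equivariant pair}, arXiv:math/0210257.

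\bibitem{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl, \textit{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. \textbf{192} (2013), 287--373.

\bibitem{MS} D.~McDuff and D.~Salamon, \textit{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc. Colloq. Publ. \textbf{52}, 2012.

\bibitem{Mit} Y.~Mitsumatsu, \textit{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier \textbf{45} (1995), 1407--1421.

\bibitem{Nie} K.~Niederkr\"uger, \textit{The plastikstufe -- a generalization of the overtwisted disk to higher dimensions}, Algebr. Geom. Topol. \textbf{6} (2006), 2473--2508.

\bibitem{Oba} T.~Oba, \textit{A note on Stein fillability of circle bundles over symplectic manifolds}, arXiv preprint, April 2024.

\bibitem{PP} P.~Popescu-Pampu, \textit{On the cohomology rings of holomorphically fillable manifolds}, Singularities II, Contemp. Math. \textbf{475}, 2008, 169--188.

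\bibitem{Wei} A.~Weinstein, \textit{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. \textbf{20} (1991), 241--251.

\bibitem{Zhou} Z.~Zhou, \textit{Symplectic fillings of asymptotically dynamically convex manifolds I}, J. Topol. \textbf{14} (2021), 112--182.

\end{thebibliography}

\end{document}
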